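\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pf}}

\begin{document}

\title{The Half-Plane Spin Glass Has Exactly One\\ Ground State Pair}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Edwards-Anderson Ising spin glass in zero field. The couplings are i.i.d., with an even, continuous, positive density and a finite first moment; the Gaussian case is included. We prove that on the half-plane $\ZZ\times\ZZ^+$ there is almost surely exactly one ground state pair. The statement covers all infinite-volume ground states, including those produced by coupling-dependent boundary conditions, and it decides the ``two or infinity'' alternative of Arguin and Damron for these distributions. On the full plane we prove that, almost surely, the interface between any two ground states has density zero.
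\end{abstract}

\section{Introduction}

\subsection{Background}

How many ground states a short-range spin glass has is one of the basic questions about disordered systems. The standard setting is the Edwards-Anderson (EA) model \cite{EA}, with formal Hamiltonian
\[
\mathcal H_J(\sigma)=-\sum_{\langle x,y\rangle}J_{xy}\sigma_x\sigma_y ,
\]
where $\sigma_x=\pm1$ and the nearest-neighbor couplings $J_{xy}$ are i.i.d.\ and symmetric. Ground states come in pairs related by a global flip. In two dimensions a single ground state pair (GSP) is expected.

This conjecture has a weak and a strong form. The weak form concerns \emph{metastates} \cite{AW}, which describe the ground states obtained from boundary conditions chosen independently of $J$. Newman and Stein \cite{NS01} showed that two GSP's sampled from a periodic metastate on $\ZZ^2$ differ by at most one domain wall. Arguin, Damron, Newman and Stein \cite{ADNS} used this to prove that the half-plane metastate, with horizontally periodic and vertically free boundary conditions, is unique and carried by one GSP. Recently Newman and Stein \cite{NS25} obtained the corresponding statement for translation-covariant metastates on $\ZZ^2$; see also \cite{NS26}.

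The strong form concerns the set of \emph{all} ground states, which a metastate need not exhaust. Arguin and Damron \cite{AD} proved that on the half-plane this set has either two elements or infinitely many. For the disordered ferromagnet, the strong form is the absence of doubly infinite geodesics in first-passage percolation. That was proved on the half-plane by Wehr and Woo \cite{WW}, and a proof for the plane appears in the preprint \cite{O}. The reduction to first-passage percolation is not available when the couplings have both signs.

Here we prove the strong form for the spin glass on the half-plane. On the way we show that the full plane has no incongruent ground states, however the boundary conditions are chosen.

\subsection{Preliminaries}\label{sec:prelim}

Throughout, the common law $\nu$ of the couplings satisfies
\begin{equation}\label{eq:nu}
\nu\text{ has an even, continuous, strictly positive density, and }\int|x|\,\nu(dx)<\infty .
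\end{equation}
The lattice is $\ZZ^2$ or $H=\ZZ\times\{0,1,2,\dots\}$. For $e=\langle x,y\rangle$ write $\sigma_e=\sigma_x\sigma_y$. We identify $\sigma$ with $-\sigma$. It is a \emph{GSP} if $\sum_{e\in\partial S}J_e\sigma_e\ge0$ for every finite set $S$ of sites, where $\partial$ denotes the edge boundary. The \emph{interface} $\sigma\Delta\sigma'$ is $\{e:\sigma_e\ne\sigma'_e\}$.

We identify each edge with its dual edge, and the dual lattice with $\ZZ^2$. Spins live on \emph{sites}; the words vertex, path and degree refer to the dual lattice. A \emph{domain wall} is a component of an interface. Let $Q_n=[-n,n]^2$, a set of dual vertices, and let $E(Q)$ be the set of edges with both ends in $Q$. Let $E_0$ consist of the two edges going up and right from the dual origin. For a function $z$ on edges, $z(A)=\sum_{e\in A}z_e$.

We use the classical description of planar ground states by frustrated plaquettes \cite{BMRU}. Put $w_e=|J_e|$, and let $T$ be the set of faces bordered by an odd number of negative couplings. A \emph{$T$-join} is an edge set whose vertices of odd degree are exactly those of $T$. On $\ZZ^2$, the map $\sigma\mapsto F=\{e:J_e\sigma_e<0\}$ is a bijection onto the $T$-joins. Call an edge set \emph{even} if all its degrees are even. Then $\sigma$ is a GSP if and only if
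\begin{equation}\label{eq:gs}
\sum_{e\in C}J_e\sigma_e=w(C\setminus F)-w(C\cap F)\ge0
\end{equation}
for every finite even $C$. In that case we also call $F$ a ground state. We say that $F$ is \emph{optimal in $Q$} if \eqref{eq:gs} holds for all even $C\subset E(Q)$. Almost surely the $w_e$ are linearly independent over $\mathbb Q$. Hence the interface of two GSP's on $\ZZ^2$ contains no circuit, and each of its edges lies on a doubly infinite path inside it.

A random object is \emph{stationary} if its joint law with $J$ is invariant under $\ZZ^2$. Stationary objects can always be made jointly stationary by taking them conditionally independent given $J$. A construction is \emph{covariant} if it commutes with translations. We use two standard facts \cite{BK,LP}, consequences of the mass-transport principle and of the Burton--Keane argument.
\begin{itemize}
\item[(S1)] One cannot covariantly select a finite nonempty subset of an infinite class in a stationary family of disjoint sets of vertices or edges.
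\item[(S2)] No component of a stationary subgraph of $\ZZ^2$ has more than two ends.
\end{itemize}

\subsection{Main Results}

\begin{theorem}\label{thm:half}
Assume \eqref{eq:nu}. For almost every $J$, the EA model on $H$ has exactly one GSP.
\end{theorem}

Every limit point of finite-volume ground states is a GSP. So, for almost every $J$, the ground states in boxes increasing to $H$ converge along the full sequence, whatever boundary conditions are imposed on the top and sides. These conditions may depend on $J$. Under \eqref{eq:nu}, this contains the main theorems of \cite{ADNS} and \cite{AD}.

\begin{theorem}\label{thm:plane}
Assume \eqref{eq:nu}. For almost every $J$ on $\ZZ^2$,
\[
\lim_{n\to\infty}\ \max_{\sigma,\sigma'}\ \frac{|(\sigma\Delta\sigma')\cap E(Q_n)|}{n^2}=0,
\]
where the maximum is over all GSP's $\sigma,\sigma'$ for $J$.
\end{theorem}

Two limitations should be stated. We do not prove uniqueness on $\ZZ^2$, since Theorem~\ref{thm:plane} leaves open the existence of interfaces of density zero. Also, \eqref{eq:nu} is more restrictive than the hypotheses of \cite{ADNS,AD}, which require neither a density nor a moment.

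Both theorems rest on a sharper statement about the plane, Theorem~\ref{thm:main} below.

\section{Packings, Metastates and Outline of the Proof}

Until Section~\ref{sec:tether} we work on $\ZZ^2$.

\subsection{Packings of Odd Cuts}

\begin{definition}
A \emph{packing} is a family $y_B\ge0$, indexed by the finite connected vertex sets $B$ with $|B\cap T|$ odd, such that every edge has nonnegative \emph{slack}
\[
s_e=w_e-\sum_{B:\,e\in\partial B}y_B .
\]
It is \emph{laminar} if any two sets in its support are disjoint or nested. A $T$-join $F$ is \emph{tight} for $y$ if $s$ vanishes on $F$ and $|F\cap\partial B|=1$ whenever $y_B>0$.
\end{definition}

A $T$-join meets each such $\partial B$ an odd number of times. For finitely supported $z$,
\begin{equation}\label{eq:basic}
\sum_e w_ez_e=\sum_e s_ez_e+\sum_B y_B\,z(\partial B).
\end{equation}
Taking $z=1_{F\Delta C}-1_F$ shows that tight joins are ground states.

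There is a converse in finite volume. Let $F$ be optimal in a square $Q$, and let $T'$ be the set of odd vertices of $F\cap E(Q)$. It agrees with $T$ away from the boundary of $Q$. The Edmonds--Johnson theorem \cite{EJ} says that, in a finite connected graph with nonnegative weights and $|T'|$ even, the least weight of a $T'$-join equals the maximum of $\sum_By_B$. Here $y\ge0$ is indexed by the vertex sets with $|B\cap T'|$ odd and has nonnegative slacks. Equality forces $F\cap E(Q)$ to be tight for every maximizer $y$, with cuts taken in the graph $(Q,E(Q))$.

Among the maximizers, first minimize $\sum y_B|B|$ and then maximize $\sum y_B|B|^2$. The sets in the support are then connected and have $|B|\le|Q|/2$, since otherwise we could move weight to an odd component or to the complement. They are also laminar. Indeed, weight on two crossing sets $B,B'$ can be moved to whichever of the pairs $B\cap B',B\cup B'$ and $B\setminus B',B'\setminus B$ is odd, without decreasing any slack. We call a measurable choice of this $y$ the \emph{packing of $F$ in $Q$}. The isoperimetric inequality $|\partial B\cap E(Q)|\ge|B|^{1/2}$ gives
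\begin{equation}\label{eq:large}
\sum_{|B|>M}y_B\le M^{-1/2}\,w(E(Q)).
\end{equation}
We write $s^M$ for the slack computed using only the sets with $|B|\le M$.

\begin{lemma}\label{lem:limit}
Let $F_n$ be a random $T$-join that is optimal in $Q_n$, and let $y^n$ be its packing in $Q_n$. View $(J,F_n,y^n)$ from a uniformly chosen vertex of $Q_n$. The resulting laws are tight. Every limit $(J,F,y)$ is stationary, $y$ is a laminar packing, and $F$ is tight for $y$.
\end{lemma}

\begin{proof}
Tightness of the laws follows from $y_B\le w_e$ for $e\in\partial B$. All the required properties pass to the limit directly, except that $s$ vanishes on $F$. In finite volume, $s^M(F_n\cap E(Q_n))=\sum_{|B|>M}y^n_B$. By \eqref{eq:large}, the limit satisfies $\EE\,s^M(F\cap E_0)\le2M^{-1/2}\EE w_e$. Let $M\to\infty$.
\end{proof}

For a stationary edge set $G$ and a stationary packing $y$, put
\[
\varepsilon(G)=\EE\,w(G\cap E_0),\qquad \operatorname{val}(y)=\sum_{B\ni0}\frac{\EE y_B}{|B|}.
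\]
If they are jointly stationary, mass transport gives
\begin{equation}\label{eq:duality}
\varepsilon(G)=\EE\,s(G\cap E_0)+\sum_{B\ni0}\frac{\EE\big[y_B\,|G\cap\partial B|\big]}{|B|}.
\end{equation}
So a stationary $T$-join $F$ has $\varepsilon(F)\ge\operatorname{val}(y)$, with equality if and only if $F$ is a.s.\ tight. The energies of two GSP's in a box of sites $\Lambda$ differ by at most $2w(\partial\Lambda)$. Hence all stationary ground states have the same value $\varepsilon_0$ of $\varepsilon$. Call a stationary packing \emph{optimal} if $\operatorname{val}(y)=\varepsilon_0$. We have proved the following.

\begin{lemma}\label{lem:cs}
The limit packings of Lemma~\ref{lem:limit} are optimal. A ground state that is jointly stationary with an optimal packing is a.s.\ tight for it.
\end{lemma}

The result behind both main theorems can now be stated.

\begin{theorem}\label{thm:main}
There is a covariant measurable GSP $\sigma^*=\sigma^*(J)$ on $\ZZ^2$, with $T$-join $F^*$, such that:
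\begin{enumerate}
\item[(a)] Every stationary ground state equals $\sigma^*$ almost surely.
\item[(b)] For each $\eta>0$ there is a covariant edge set $X_\eta=X_\eta(J)$, with $\PP(e\in X_\eta)\le\eta$ for all $e$, such that
\[
\EE\max_F\big|\big((F\Delta F^*)\cap E(Q_L)\big)\setminus X_\eta\big|=o(L)\qquad(L\to\infty).
\]
The maximum is over all $T$-joins that are optimal in $Q_{4L}$.
\end{enumerate}
\end{theorem}

\subsection{Outline of Proof}

The bound in (b) is $o(L)$, not just $o(L^2)$. So among $L$ concentric contours, a given ground state agrees with $\sigma^*$ on most of them, except at the $O(\eta L)$ edges of $X_\eta$. In the half-plane, a linear algebra argument shows that $k$ free edges on a contour can influence at most $k+1$ edges of the $x$-axis. It follows that no domain wall touches the axis, and a local modification of the couplings then removes all domain walls.

To prove Theorem~\ref{thm:main}, we first show that the tight joins of a laminar packing split into independent blocks with at most four states each (Section~\ref{sec:tight}). This makes metastates atomic (Section~\ref{sec:meta}), and a fluctuation argument then gives (a) (Section~\ref{sec:unique}). As a result $F^*$ is the \emph{only} tight join, so every deviation from it has a positive local cost. Section~\ref{sec:excess} uses the symmetry of $\nu$ to show that the total cost in $Q_L$ is $o(L)$.

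The intermediate statement that a covariant metastate is a point mass is due to Newman and Stein \cite{NS25}. So is the plan of proving it by first excluding space-filling droplets. We need it for a specific class of metastates and with only a first moment, so we give a complete proof, based on Section~\ref{sec:tight}.

\subsection{Tight Joins}\label{sec:tight}

\begin{proposition}\label{prop:blocks}
Let $y$ be an optimal laminar packing. Let $\mathcal T$ be its set of tight joins, and $D$ the set of edges on which they do not all agree. Almost surely $D$ has a covariant partition into \emph{blocks}, each a union of components of $D$, with two properties. The elements of $\mathcal T$ have at most four restrictions to each block, and restrictions to different blocks can be combined freely.
\end{proposition}

\begin{proof}
Let $\LL$ be the support of $y$. Edges of $D$ have zero slack. So \eqref{eq:basic} and rational independence give
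\begin{equation}\label{eq:generic}
z:D\to\mathbb Q\text{ finitely supported},\quad z(\partial B)=0\text{ for all }B\in\LL\quad\Longrightarrow\quad z=0 .
\end{equation}
For $B\in\LL$, let $E[B]$ be the set of edges touching $B$, and put $d(B)=|D\cap\partial B|$. The \emph{exit} of $F\in\mathcal T$ from $B$ is its unique edge in $\partial B$. If $F,F'\in\mathcal T$ have the same exit, laminarity lets us apply \eqref{eq:generic} to $(1_F-1_{F'})1_{E[B]}$. Thus the exit determines $F\cap E[B]$, and there are $\max\{1,d(B)\}$ such restrictions. Since $d(B)\ne1$, it follows that $d$ is monotone under inclusion.

\emph{Step 1: a counting inequality.} The \emph{nodes} of $B\in\LL$ are the maximal members of $\LL$ strictly inside $B$, which we call \emph{proper} nodes, and the remaining single vertices of $B$. The proper nodes of $\ZZ^2$ are the nonempty sets $\bigcup\{B\in\LL:x\in B\}$, $x\in\ZZ^2$. They may be infinite. The other nodes of $\ZZ^2$ are again the remaining vertices. For $B\in\LL\cup\{\ZZ^2\}$, let $\Gamma_B$ be the multigraph on the nodes of $B$ formed by the edges of $D$ that join distinct nodes. We claim that
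\begin{equation}\label{eq:hall}
\text{any $m$ edges of $\Gamma_B$ touch at least $m$ proper nodes.}
\end{equation}
Otherwise some nonzero rational $z$ on these edges sums to zero at every proper node. In each proper node touched, choose $B'\in\LL$ containing all ends of these edges that lie in the node. Extend $z$ to $E[B']$ as $\sum_{e\in D\cap\partial B'}z_e1_{F_e\cap E[B']}$, where $F_e\in\mathcal T$ has exit $e$. The coefficients sum to zero. Hence the extension is supported in $D$ and sums to zero on the boundary of each member of $\LL$ inside $B'$. By laminarity it also sums to zero on all other boundaries of members of $\LL$. This contradicts \eqref{eq:generic}.

Let $B\in\LL$ have proper nodes $B_i$. Counting degrees in $\Gamma_B$ and using \eqref{eq:hall} gives $\sum_i(d(B_i)-2)_+\le d(B)$. Therefore
\begin{equation}\label{eq:super}
\sum_i(d(B_i)-4)_+\le(d(B)-4)_+ .
\end{equation}
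Indeed, this follows from the preceding inequality if at least two terms are positive, and from monotonicity otherwise.

\emph{Step 2: the top level.} Let $\mathbb G$ be the subgraph of $\ZZ^2$ consisting of $D$ and the edges inside nodes of $\ZZ^2$. The blocks are the nonempty intersections of $D$ with components of $\mathbb G$. Each parity or cut constraint defining $\mathcal T$ involves at most one block, so $\mathcal T$ is a product over blocks.

Each edge of $D$ lies on a doubly infinite path in $D$. So a component of $\mathbb G$ that meets $D$ is infinite, and no finite node has degree one in $\Gamma=\Gamma_{\ZZ^2}$. By (S1), an infinite node has degree $0$ or $\infty$. By \eqref{eq:hall}, each component of $\Gamma$ has at most one cycle, and so by (S1) it has none. Thus $\Gamma$ is a forest without leaves. By (S2) applied to $\mathbb G$, all its degrees are at most two.

A block therefore lies either in a doubly infinite chain of finite nodes, or inside one infinite node. In a chain, the state of one connecting edge determines the other connecting edges by parity, and hence the whole block. Such a block has two states.

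\emph{Step 3: infinite nodes.} Call a member of $\LL$ \emph{bad} if it is minimal among those with $d>4$. Bad sets are disjoint and lie in infinite nodes. By \eqref{eq:super}, each $B\in\LL$ contains at most $d(B)$ of them. Apply this to the maximal members of size at most $n$. By mass transport, the density of bad sets of size at most $n$ is at most twice the density of edges that lie inside an infinite node but inside no member of $\LL$ of size at most $n$. The latter density tends to zero as $n\to\infty$. So there are no bad sets, and an infinite node carries at most four states.
\end{proof}

\subsection{Excitation Metastates}\label{sec:meta}

We use a version of the excitation metastate of \cite{NS01,ADNS}, recorded as a single energy function. Let $I$ be a lower semicontinuous function from configurations to $[0,\infty]$, with minimum zero. It is determined by its minima $I(C)$ over the nonempty cylinder sets $C$, and convergence refers to these coordinates. For finitely supported $h$, let $I^h$ be the function $I(\sigma)-\sum_eh_e\sigma_e$, shifted to have minimum zero.

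\begin{definition}
A \emph{metastate} is a stationary law of $(J,I)$ such that
\begin{enumerate}
\item[(i)] $I(\sigma')=I(\sigma)+\sum_eJ_e(\sigma_e-\sigma'_e)$ if $\sigma$ and $\sigma'$ differ at finitely many sites;
\item[(ii)] for each finite edge set $A$, the vector $J_A$ is independent of $(J_{A^c},I^{-J_A})$.
\end{enumerate}
\end{definition}

By (i), each $I(C)$ is finite and minimizers of $I$ are GSP's. A minimizer has $\sigma_e=+1$ or $-1$ according as $J_e$ is above or below a \emph{critical value} determined by $I^{-J_e}$. By (ii), $J_e$ a.s.\ differs from this value, so the minimizer $\alpha$ is a.s.\ unique. Let $\kappa_J$ be its law given $J$. A mixture of two metastates is again a metastate.

\begin{lemma}\label{lem:exist}
Let $(\phi_e)$ be a covariant family of continuous functions of finitely many couplings, with $|\phi_e|\le1$. There is a metastate such that, for every stationary ground state $\sigma$,
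\[
\EE\sum_{e\in E_0}\phi_e\alpha_e\ \ge\ \EE\sum_{e\in E_0}\phi_e\sigma_e .
\]
\end{lemma}

\begin{proof}
On the torus of side $L$ use the couplings $J_e+L^{-1/2}\phi_e(J)$. Let $I_L$ be the energy minus its minimum, and let $\alpha^L$ be a minimizer. We have $I_L(C)\le2\sum(w_e+1)$, the sum being over a finite set that depends only on $C$. So $(J,I_L,\alpha^L)$ has a subsequential limit, which is stationary and satisfies (i). Recomputing $I_L$ with $J_A$ replaced by zero, also inside $\phi$, gives a function of $J_{A^c}$ that differs from $I_L^{-J_A}$ by $O(L^{-1/2})$. This proves (ii).

Identify the torus with a box. For the unperturbed couplings, the restriction of $\sigma$ has expected energy within $O(L)$ of the minimum. Comparing it with $\alpha^L$ gives $L^{-1/2}\,\EE\sum_e\phi_e(\alpha^L_e-\sigma_e)\ge-O(L)$. Divide by $L^{3/2}$ and pass to the limit.
\end{proof}

Now fix a metastate. Let $I,I'$ be conditionally independent samples given $J$, with minimizers $\alpha,\beta$. The first assertion of the next lemma is the theorem of \cite{NS01}. Our proof uses the pivotal-edge method of Lyons and Schramm \cite{LS}.

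\begin{lemma}\label{lem:onewall}
Almost surely $\alpha\Delta\beta$ has at most one domain wall, and $\kappa_J$ is purely atomic.
\end{lemma}

\begin{proof}
By (S2), each domain wall $\gamma$ is a doubly infinite path. Define
\[
W(\gamma)=\sup_{P\subset\gamma\text{ finite}}\ \inf\Big\{\sum_{e\in C}J_e\alpha_e:\ C\supset P\text{ finite and even}\Big\}\in[0,\infty].
\]
Put $W_e=W(\gamma)$ for $e\in\gamma$, and $W_e=\infty$ off the interface. We first show that $W_e=\infty$ a.s.

Suppose not. Consider the modification that adds $\delta\alpha_e$ to $J_e$ and keeps fixed the other couplings, $I^{-J_e}$ and $(I')^{-J_e}$. Since $J_e$ is not critical, there are $\delta>0$ and an event $\mathcal A\subset\{W_e<\infty\}$ of positive probability on which $\alpha_e$ is constant, $J_e$ is bounded, and the modification changes neither $\alpha$ nor $\beta$. There it raises $W_e$ by $\delta$. By (ii) and \eqref{eq:nu}, it maps $\PP|_{\mathcal A}$ to a measure bounded by $C\,\PP$, for some constant $C$.

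Given $\epsilon>0$, choose covariant local functions $\widetilde W_f$ of $(J,\alpha,\beta)$ such that the event $\{W_f<\infty,\ |W_f-\widetilde W_f|\ge\delta/2\}$ has probability at most $\epsilon$. Call $f$ \emph{misjudged} on this event. By mass transport, the probability that one of the two edges $n$ steps from $e$ along its wall is misjudged is at most $4\epsilon$. So on $\mathcal A$, except with probability $4(1+C)\epsilon$, these edges are misjudged neither before nor after the modification. Their values of $\widetilde W$ must then change. But they leave every bounded set as $n\to\infty$, and $\widetilde W$ is local. For small $\epsilon$ this is a contradiction.

Now suppose there are at least two walls. Assign each vertex to its nearest wall, breaking ties by i.i.d.\ labels on the walls. The resulting cells are infinite and connected, so $O(n)$ of them meet $Q_n$. By planarity there are $O(n)$ adjacent pairs among these. Hence every adjacent pair has infinitely many common boundary edges. Otherwise, selecting one edge for each pair with finitely many would give an expected number of order $n^2$ in $Q_n$.

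Let $\gamma,\gamma'$ have adjacent cells. A \emph{$K$-link} is a path from $\gamma$ to $\gamma'$ through a common boundary edge, with length and weight at most $K$. For large $K$ such links exist. By (S1), applied to the common boundary edges, their starting points are then unbounded in both directions along $\gamma$. Take two $K$-links far out in opposite directions. Adding them modulo two to the segments of $\gamma$ and $\gamma'$ between them gives a finite even set $C$, which contains any prescribed finite part of $\gamma$. Since $\alpha_e=-\beta_e$ on the walls,
\[
\sum_{e\in C}J_e\alpha_e+\sum_{e\in C}J_e\beta_e\le4K .
\]
Both sums are nonnegative, so $W(\gamma)\le4K$, a contradiction.

Finally, take an optimal laminar packing $y$, conditionally independent of $(\alpha,\beta)$ given $J$. Both $\alpha$ and $\beta$ are tight, and they differ in at most one block. By Proposition~\ref{prop:blocks}, given $(J,y,\alpha)$, the sample $\beta$ lies a.s.\ in a countable set. So $\kappa_J$ is atomic.
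\end{proof}

\begin{lemma}\label{lem:droplet}
Suppose that $J'$ agrees with $J$ off a fixed finite set, and that $(J',I^{J'-J})$ has the law of $(J,I)$. Let $\alpha'$ minimize $I^{J'-J}$. Then $\EE|(\alpha\Delta\alpha')\cap E(Q_n)|=o(n^2)$.
\end{lemma}

\begin{proof}
We first show that, almost surely,
\begin{equation}\label{eq:atoms}
I(\sigma)=\infty\quad\text{for every atom }\sigma\ne\alpha\text{ of }\kappa_J .
\end{equation}
Fix $p>0$, and let $\mathcal S_J$ be the set of atoms of mass at least $p$. Let $\mu_J$ be the conditional expectation, given $J$, of $\sum\delta_{I(\sigma)-I(\sigma')}$. The sum is over ordered pairs in $\mathcal S_J$ on which $I$ is finite. By ergodicity, the finite measure $\mu_J$ is a.s.\ constant.

Fix an edge $e$ and all other couplings, and let $t=J_e$ vary outside a null set. By (ii), the mass $\kappa_J(\{\sigma\})$ is nondecreasing in $t$ if $\sigma_e=1$, and nonincreasing otherwise. Since $|\mathcal S_J|\le1/p$, the line splits into finitely many intervals on which $\mathcal S_J$ is constant. On such an interval, again by (ii),
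\[
\widehat\mu_J(\xi)=c_0(\xi)+c_+(\xi)e^{2i\xi t}+c_-(\xi)e^{-2i\xi t},
\]
where $c_\pm$ are the Fourier transforms of finite measures coming from the pairs with $\sigma_e\ne\sigma'_e$. The left side does not depend on $t$. So $c_\pm(\xi)=0$ for $\xi\ne0$, and by continuity for $\xi=0$. Thus there are a.s.\ no such pairs. As $e$ and $p$ are arbitrary and $\alpha$ is an atom, \eqref{eq:atoms} follows.

Now $I(\alpha')\le K:=2\sum_e|J'_e-J_e|$. View $(J,I,\alpha,\alpha')$ from a uniform vertex of $Q_n$, and take any subsequential limit $(J,I,\alpha,\sigma)$, jointly with $K$. The triple $(J,I,\alpha)$ has its original law. The pair $(J,\sigma)$ has the law of $(J,\alpha)$, so $\sigma$ is an atom of $\kappa_J$. Also $I(C)\le K$ for every cylinder $C$ containing $\sigma$, so $I(\sigma)<\infty$. By \eqref{eq:atoms}, $\sigma=\alpha$, which proves the lemma.
\end{proof}

\subsection{Uniqueness of the stationary ground state in the full plane}\label{sec:unique}

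The next proof combines the fluctuation method of Aizenman and Wehr \cite{AW} with the positivity behind Hu's Gaussian covariance inequality for convex functions \cite{Hu}.

\begin{proposition}\label{prop:point}
For every metastate, $\kappa_J$ is a.s.\ a point mass.
\end{proposition}

\begin{proof}
The open region under the density of $\nu$ can be tiled by dyadic squares. So $\nu$ is a mixture of uniform laws on intervals of length at most one. We may therefore write $J_e=a_e+b_e\Phi(g_e)$. Here the pairs $(a_e,b_e)$ are i.i.d.\ with $0<b_e\le1$, $\Phi$ is the standard normal distribution function, and $g_e=g_e(1)$ for independent Brownian motions $g_e(t)$. Sample $I,I'$ independently from their law given $J$. Put $c_e=b_e\Phi'(g_e)\in(0,1]$ and $m_e=\EE[\alpha_e\mid J]$.

Let $\Lambda$ be a box of sites, $A$ the set of edges inside it, and $N=|A|$. By the ergodic theorem, as $\Lambda$ grows,
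\[
q_N:=\frac1N\sum_{e\in A}c_e^2(\alpha_e-m_e)(\beta_e-m_e)\longrightarrow q\quad\text{in }L^1,\qquad \EE q=0 .
\]
Suppose the proposition fails. Then $|m_e|<1$ with positive probability, for some $e$. Atomicity gives $\PP(\alpha=\beta\mid J)>0$ a.s., so $\EE[q;\alpha=\beta]>0$. Hence $\mathcal A=\{q<-\theta\}$ has positive probability for some $\theta>0$.

Let $\FF_0$ be generated by $a$, $b$, the Brownian paths off $A$, and the functions $I^{-J_A}$, $(I')^{-J_A}$. By (ii), the paths on $A$ are independent of $\FF_0$. Let $\FF_t$ add these paths up to time $t$. Resampling them does not change $q$. This follows from Lemma~\ref{lem:droplet} for $\alpha$ and $\beta$, and from approximation by local functions for $m$. So $q$ is $\FF_0$-measurable up to null sets.

Given $\FF_0$, define
\[
f(g_A)=\max_\sigma\Big\{\sum_{e\in A}(a_e+b_e\Phi(g_e))\sigma_e-I^{-J_A}(\sigma)\Big\},
\]
and define $f'$ from $I'$ in the same way. By (i), both lie between $\max_\sigma\sum_AJ_e\sigma_e-2w(\partial\Lambda)$ and $\max_\sigma\sum_AJ_e\sigma_e$. Hence
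\begin{equation}\label{eq:bdry}
|f-f'|\le2w(\partial\Lambda).
\end{equation}
Their gradients are a.e.\ $(c_e\alpha_e)$ and $(c_e\beta_e)$. Let $u_t,u'_t$ be the conditional expectations of these gradients given $\FF_t$. The martingale $M_t=\EE[f-f'\mid\FF_t]$ has total quadratic variation $V=\int_0^1|u_t-u'_t|^2dt$. We bound $V$ from below on $\mathcal A$.

By It\^o's formula, $\langle u_t,u'_t\rangle$ has drift $\tr(\mathsf H_t\mathsf H'_t)$. Here $\mathsf H_t,\mathsf H'_t$ are the Hessians of $f,f'$ after smoothing by a Gaussian of variance $1-t$. Since $|\Phi''|\le1$, the function $f+|g_A|^2/2$ is convex, so $\mathsf H_t+\mathrm{Id}$ is positive semidefinite. Since $|\partial_ef|\le1$, we have $|\tr\mathsf H_t|\le N(1-t)^{-1/2}$. The same holds for $f'$. Thus
\[
\tr(\mathsf H_t\mathsf H'_t)\ge-\tr\mathsf H_t-\tr\mathsf H'_t-N\ge-3N(1-t)^{-1/2},
\]
and consequently
\begin{equation}\label{eq:convex}
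\langle u_t,u'_t\rangle\le\EE\big[\langle u_1,u'_1\rangle\mid\FF_t\big]+6N\sqrt{1-t}.
\end{equation}

Let $v_e(t)$ be the expectation of $c_em_e$ given $a$, $b$ and all the Brownian paths up to time $t$. The vector $v(t)=(v_e(t))_{e\in A}$ is $\FF_t$-measurable. We have $|u_t-u'_t|^2\ge-4\langle u_t-v(t),u'_t-v(t)\rangle$. Together with \eqref{eq:convex}, this gives
\[
\frac{|u_t-u'_t|^2}{N}\ge-4\,\EE[q_N\mid\FF_t]-24\sqrt{1-t}-16\,\EE\Big[\frac1N\sum_{e\in A}|v_e(t)-v_e(1)|\ \Big|\ \FF_t\Big].
\]
The first term tends to $-4q$ in $L^1$. The last average is a spatial average of a covariant function of an i.i.d.\ field, so it tends in $L^1$ to a constant. That constant tends to zero as $t\to1$, by martingale convergence. So for some $t_0<1$ and each $t\in[t_0,1]$, the right side converges in $L^1$ to a variable that is at least $3\theta$ on $\mathcal A$. Put $c=\theta(1-t_0)$. Integrating in $t$ gives $\PP(\mathcal A,\ V<2cN)\to0$.

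Choose $C$ such that $\mathcal A_N=\mathcal A\cap\{2w(\partial\Lambda)\le C\sqrt N\}$ has probability tending to $\PP(\mathcal A)$. This event is in $\FF_0$. For $\lambda>0$, the exponential martingale and \eqref{eq:bdry} yield
\[
\PP(\mathcal A_N)=\EE\Big[\exp\Big(\frac{\lambda(M_1-M_0)}{\sqrt N}-\frac{\lambda^2V}{2N}\Big);\mathcal A_N\Big]\le e^{2\lambda C}\big(e^{-c\lambda^2}+o(1)\big).
\]
Letting $N\to\infty$ and then $\lambda\to\infty$ gives $\PP(\mathcal A)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Applying Proposition~\ref{prop:point} to mixtures shows that all metastates give the same GSP $\sigma^*(J)$. Let $\sigma$ be a stationary ground state. Lemma~\ref{lem:exist}, applied to $\phi$ and $-\phi$, gives $\EE\sum_{e\in E_0}\phi_e(\sigma_e-\sigma^*_e)=0$ for all $\phi$. So $\EE[\sigma_e\mid J]=\sigma^*_e\in\{\pm1\}$, and $\sigma=\sigma^*$.
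\end{proof}

\begin{corollary}\label{cor:ystar}
There is an optimal packing $y^*$, a covariant function of $J$, whose only tight join is a.s.\ $F^*$.
\end{corollary}

\begin{proof}
Let $y$ be optimal and laminar. Choose a state uniformly and independently in each block of Proposition~\ref{prop:blocks}. The result is a stationary ground state, so it equals $F^*$. Hence $F^*$ is the only tight join of $y$. Put $y^*=\EE[y\mid J]$. Almost surely, every join that is tight for $y^*$ is tight for $y$.
\end{proof}

\section{Proofs}

\subsection{The excess of a ground state}\label{sec:excess}

Let $s^*$ be the slack of $y^*$. The \emph{excess} of a $T$-join $F$ in a square $Q$ is
\[
R(F,Q)=s^*(F\cap E(Q))+\sum_{B:\,\partial B\subset E(Q)}y^*_B\big(|F\cap\partial B|-1\big).
\]
All its terms are nonnegative. We will show that the excess of an optimal join is sublinear. Write $\dist_s$ for the first-passage distance with edge lengths $s$.

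\begin{lemma}\label{lem:zero}
Let $y$ be an optimal packing with slack $s$, and let $u$ be a coordinate unit vector. Then
\[
\EE\sum_{B:\,|B\cap\{0,nu\}|=1}y_B=o(n)\qquad\text{and}\qquad\EE\dist_s(0,nu)=o(n).
\]
\end{lemma}

\begin{proof}
Let $e=\langle0,u\rangle$. For every $M$, the first expectation is at most
\[
2\sum_{B\ni0,\ |B|\le M}\EE y_B+n\sum_{|B|>M,\ e\in\partial B}\EE y_B .
\]
The last sum tends to zero as $M\to\infty$. This proves the first claim.

For the second, average the packing $\EE[y\mid J]$ over the four lattice rotations. The result is optimal, and its slack $\bar s$ is at least $\frac14\EE[s\mid J]$. Distances are concave in the edge lengths, so $\EE\dist_s\le4\,\EE\dist_{\bar s}$. We may therefore assume that $y$ is a function of $J$ which commutes with translations and rotations.

By the subadditive ergodic theorem, $\dist_s(0,nx)/n\to\mu(x)$ in $L^1$ for each $x\in\ZZ^2$, where $\mu$ is a deterministic seminorm. Being invariant under a quarter turn, $\mu$ is zero or a norm. Suppose it is a norm. Then there is $c>0$ such that, as $n\to\infty$ along the multiples of a large integer $M$,
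\begin{equation}\label{eq:linear}
\PP\big(\dist_s(0,Q_n\setminus Q_{n-1})\ge cn\big)\to1 .
\end{equation}
To see this, apply the convergence to the $8M$ boundary points in $(n/M)\ZZ^2$. Every other boundary point is joined to one of these by at most $n/M$ boundary edges, whose total weight is controlled by the law of large numbers.

Put $\ell=2n+1$. Pair the points of $\ell\ZZ^2$ by horizontal segments of length $\ell$, periodically with period $2\ell$. Shift this pattern by an independent uniform vector modulo $2\ell$, and let $S$ be the shifted point set. Let $J'$ be $J$ with the signs reversed on the segments. It has the law of $J$, the same weights $w$, and frustrated set $T\Delta S$. So $G=F^*(J')$ is a stationary $(T\Delta S)$-join with $\varepsilon(G)=\varepsilon_0$. It meets $\partial B$ whenever $y_B>0$ and $B\cap S=\emptyset$. By \eqref{eq:duality},
\begin{equation}\label{eq:toggle}
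\EE\,s(G\cap E_0)\le\sum_{B\ni0}\frac{\EE y_B}{|B|}\min\Big\{1,\frac{|B|}{\ell^2}\Big\}=o(1/\ell).
\end{equation}
The last step is dominated convergence, since $\ell\min\{1,|B|/\ell^2\}\le|B|^{1/2}\le|\partial B|$ and $\sum_{B\ni0}\EE y_B|\partial B|/|B|\le2\EE w_e$.

The odd vertices of $G\Delta F^*$ are exactly those of $S$. So this set contains a path from each $x\in S$ to the boundary of $x+Q_n$. These boxes are disjoint, and $s$ vanishes on $F^*$. Hence
\[
\ell^{-2}\,\EE\dist_s(0,Q_n\setminus Q_{n-1})\le\EE\,s(G\cap E_0).
\]
With \eqref{eq:toggle}, this contradicts \eqref{eq:linear}.
\end{proof}

\begin{proposition}\label{prop:excess}
As $L\to\infty$, $\ \EE\max\{R(F,Q_L):F\text{ optimal in }Q_{3L}\}=o(L)$.
\end{proposition}

\begin{proof}
Let $F_L$ be a maximizer, and let $y^L$ be its packing in $Q_{3L}$. Pass to a subsequence along which $\EE R(F_L,Q_L)/L$ tends to its upper limit and the laws in Lemma~\ref{lem:limit} converge, jointly with $F^*$. The limit packing $y$ is optimal. The limit join is $F^*$, by Theorem~\ref{thm:main}(a). Hence
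\begin{equation}\label{eq:sparse}
\EE|(F_L\Delta F^*)\cap E(Q_{3L})|=o(L^2).
\end{equation}
For $S\subset Q_{3L}$, let $Y^*(S)$ and $Y^L(S)$ be the sums of $y^*_B$ and of $y^L_B$ over the sets with $|B\cap S|$ odd. Their sum $Y$ satisfies $Y(S\Delta S')\le Y(S)+Y(S')$, and $Y(\{x,x'\})\le2w_{xx'}$ for neighbors $x,x'$.

Let $Q$ be a square with $Q_L\subset Q\subset Q_{3L}$. Put $z=(1_{F_L}-1_{F^*})1_{E(Q)}$, and let $S$ be the set of odd vertices of its support. These vertices lie on the boundary circuit of $Q$ and touch $F_L\Delta F^*$. If $y^*_B>0$, then $z(\partial B)\ge-1$ and $z(\partial B)\equiv|B\cap S|\pmod2$. So \eqref{eq:basic} gives $\sum w_ez_e\ge R(F_L,Q_L)-Y^*(S)$. The same argument for $-z$ and $y^L$ gives $-\sum w_ez_e\ge-Y^L(S)$. Thus
\[
R(F_L,Q_L)\le Y(S).
\]

Fix $n$. Take $Q=x+Q_k$, where $x\in[0,n)^2$ and $k\in[L+n,2L]$ is a multiple of $n$. Cut its boundary circuit into straight segments $\pi$ of $n$ edges. Since $|S|$ is even, $S$ is the set of odd vertices of a subset of the circuit. That subset contains all or none of any segment that avoids $S$. Therefore $Y(S)\le\sum_\pi Z(\pi)$, where
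\[
Z(\pi)=Y(\text{endpoints of }\pi)+2w(\pi)\,1\{\pi\text{ touches }F_L\Delta F^*\}.
\]
For large $L$ there are at least $nL/2$ choices of $(x,k)$, and a given segment is used by at most one. Averaging over these choices gives
\begin{equation}\label{eq:average}
\frac{\EE R(F_L,Q_L)}{L}\le\frac Cn\,\EE Z(\pi),
\end{equation}
where $C$ is an absolute constant and $\pi$ is a uniformly chosen segment of $n$ edges in $Q_{3L}$.

Let $L\to\infty$. The second term of $Z$ has mean tending to zero, by \eqref{eq:sparse} and uniform integrability. The contribution of $Y^*$ is $o(n)$ by Lemma~\ref{lem:zero}. Finally, let $x,x'$ be the endpoints of $\pi$. For $M\ge n$ and $x+Q_M\subset Q_{3L}$,
\[
Y^L(\{x,x'\})\le\sum_{|B|\le M,\ |B\cap\{x,x'\}|=1}y^L_B+\min_P s^M(P).
\]
Here $s^M$ is computed from $y^L$, and $P$ ranges over the paths from $x$ to $x'$ in $x+Q_M$. The right side is a continuous local function bounded by $2w(\pi)$. So its mean converges to the corresponding mean for $y$. As $M\to\infty$, that mean tends to the sum of the two expectations in Lemma~\ref{lem:zero}, averaged over the two directions. Hence $\limsup_L\EE Z(\pi)=o(n)$, and \eqref{eq:average} completes the proof.
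\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Call $e\in x+E_0$ \emph{$r$-rigid} if every $T$-join $F$ with $e\in F\Delta F^*$ has $R(F,x+Q_r)\ge1/r$. This property is monotone in $r$. If it failed for all $r$, compactness would give a tight join for $y^*$ that differs from $F^*$ at $e$. By Corollary~\ref{cor:ystar}, we can therefore choose $r$ such that the set $X_\eta$ of edges that are not $r$-rigid has $\PP(e\in X_\eta)\le\eta$. Each term of the excess belongs to the boxes of at most $2|Q_r|$ edges. Hence
\[
\big|\big((F\Delta F^*)\cap E(Q_L)\big)\setminus X_\eta\big|\le2r|Q_r|\,R(F,Q_{L+r}).
\]
Now apply Proposition~\ref{prop:excess}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Let $N_L$ be the maximum of $|(\sigma\Delta\sigma^*)\cap E(Q_L)|$ over all GSP's. Since $\eta$ is arbitrary, Theorem~\ref{thm:main}(b) gives $\EE N_L=o(L^2)$. Tile the plane by translates of $Q_L$. The ergodic theorem gives, almost surely,
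\[
\limsup_{n\to\infty}\frac{N_n}{|Q_n|}\le\frac{\EE N_L+|\partial Q_L|}{|Q_L|}.
\]
Let $L\to\infty$.
\end{proof}

\subsection{Tethered domain walls}\label{sec:tether}

Following \cite{ADNS}, call a domain wall in $H$ \emph{tethered} if it contains an edge of the $x$-axis. We exclude such walls with a deterministic lemma. Its proof uses a weighted Tutte matrix \cite{Tutte}. Bounding a number of relevant elements by a rank is in the spirit of the representative-set method of \cite{KW}.

\begin{lemma}\label{lem:rank}
Let $V$ be a finite connected graph and let $T$ be a set of its vertices. Attach to $V$ pendant edges of two kinds: a set $K$ of \emph{terminals} and a nonempty set of \emph{sinks}. Give all edges real weights with distinct subset sums. For $\tau\subset K$, call an edge set $F$ \emph{$\tau$-admissible} if $F\cap K=\tau$ and its odd vertices in $V$ are exactly those of $T$. Let $F_\tau$ be the $\tau$-admissible set of least weight. Then at most $|K|+1$ sinks belong to some but not all of the $F_\tau$.
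\end{lemma}

\begin{proof}
Admissible sets exist because $V$ is connected and has a sink. We may assume that $F_\emptyset$ contains every sink. Indeed, for a sink $b\notin F_\emptyset$ we can replace each $F$ by $F\Delta\{b\}$, negate $w_b$, and change $T$ at the endpoint of $b$.

Suppose that $\tau$ and $\tau'$ differ in one terminal. Then $F_\tau\Delta F_{\tau'}$ contains a trail from that terminal to a sink. Exchanging the rest of this symmetric difference between $F_\tau$ and $F_{\tau'}$ preserves admissibility and the total weight. By uniqueness, the rest is empty. So $F_\tau$ and $F_{\tau'}$ differ in exactly one sink.

List the subsets of $K$ in order of size. Let $b_1,\dots,b_m$ be the sinks missing from some $F_\tau$, in the order in which they first go missing, say at $\tau_1,\dots,\tau_m$. By the previous paragraph the $\tau_i$ are distinct. So
\begin{equation}\label{eq:triangular}
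b_i\notin F_{\tau_i},\qquad b_j\in F_{\tau_i}\quad\text{for }j>i.
\end{equation}
We must show that $m\le|K|+1$.

Join the free ends of the sinks into a vertex $o\notin T$, and attach a new terminal $*$ to $o$. Let $\hat\tau$ be $\tau$ or $\tau\cup\{*\}$, whichever has the parity of $|T|$. Build an auxiliary graph as follows. Each $v\in V\cup\{o\}$ gets a node $(v,e)$ for each incident edge $e$, and one further node if $\deg v+1_{v\in T}$ is odd. Nodes at the same vertex are joined by edges of weight zero. The two nodes of a non-terminal edge $e$ are joined by an edge of weight $w_e$. We identify each terminal with its node.

Let $W_\tau$ be the set of all nodes except those of $\hat\tau$. Recording which pairs $(v,e),(v',e)$ are matched maps the perfect matchings of $W_\tau$ onto the $\tau$-admissible sets. This map preserves weights up to the constant $w(\tau)$. Put $W'_\tau=W_\tau\Delta\{*\}$. For a sink $b$, the perfect matchings of $W'_\tau\setminus\{(o,b)\}$ map in the same way onto the $\tau$-admissible sets that avoid $b$, because the number of nodes at $o$ has kept its parity.

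Let $M$ be the skew-symmetric matrix with entries $\pm x_{ij}t^{\mathrm{weight}(ij)}$ on the edges of the auxiliary graph and zero elsewhere. The $x_{ij}$ are independent indeterminates. We work in the fraction field of polynomials with real powers of $t$. The \emph{order} of a polynomial is its least exponent of $t$. Orders extend to quotients by subtraction, and $0$ has order $+\infty$. Distinct matchings give distinct monomials, so the order of a principal Pfaffian $\Pf M[W]$ is the least weight of a perfect matching of $W$.

Define a vector, equal to zero off $W'_\tau$, by
\[
p_\tau(i)=\pm\frac{\Pf M[W'_\tau\setminus\{i\}]}{\Pf M[W_\tau]},\qquad i\in W'_\tau ,
\]
with alternating signs. The set $W'_\tau$ has odd size, so the Pfaffian expansion gives $(Mp_\tau)(j)=0$ for all $j\in W'_\tau$. In particular this holds for every non-terminal node $j$. The non-terminal rows of $M$ are independent, since $M[W_\tau]$ is invertible. Hence all the $p_\tau$ lie in one space of dimension $|K|+1$.

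The coordinate $p_\tau(o,b)$ has nonnegative order, and its order is zero exactly when $b\notin F_\tau$. By \eqref{eq:triangular}, the matrix $\big(p_{\tau_i}(o,b_j)\big)_{i,j\le m}$ has entries of order zero on the diagonal and of positive order above it. So its determinant has order zero, and is nonzero. Thus $m\le|K|+1$.
\end{proof}

Call an edge of $H$ \emph{undetermined} if two GSP's on $H$ disagree on it. By compactness, this event is a decreasing intersection of local events, so it is measurable.

\begin{proposition}\label{prop:axis}
Almost surely no edge of the $x$-axis is undetermined.
\end{proposition}

\begin{proof}
Suppose that each is undetermined with probability $p>0$, and fix $0<\eta<p/200$. Extend $J$ to i.i.d.\ couplings on $\ZZ^2$, so that $\sigma^*$ and $X_\eta$ are defined. Index the faces of $H$ by $\ZZ\times\{0,1,\dots\}$. For $L<k\le2L$, let $V_k=[-k,k]\times[0,k]$, and let $C_k$ be the set of edges between $V_k$ and the other faces of $H$. The sets $C_k$ are disjoint. Let $K_k$ consist of the edges of $C_k$ that lie in $X_\eta$ or touch a face of height at most $\eta L$. Then $\EE|K_k|\le11\eta L$ for large $L$.

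Say that $k$ is \emph{good} for a GSP $\sigma$ on $H$ if $\sigma$ agrees with $\sigma^*$ on $C_k\setminus K_k$. The edges of the $C_k$ above height $\eta L$ are covered by $O(\eta^{-2})$ squares of radius $\lfloor\eta L/10\rfloor$ whose fourfold enlargements lie in $H$. A GSP on $H$, extended arbitrarily to $\ZZ^2$, is optimal in each enlargement. So Theorem~\ref{thm:main}(b) shows that, with probability tending to one, every GSP on $H$ has at least $9L/10$ good values of $k$.

By the ergodic theorem, with probability tending to one, at least $pL$ axis edges below $V_L$ are undetermined. By Markov's inequality, $\sum_k|K_k|\le22\eta L^2$ with probability at least $1/2$. On this event at least $L/2$ values of $k$ have $|K_k|\le44\eta L$.

Fix $J$ in all three events. For each undetermined axis edge below $V_L$, choose two GSP's that disagree on it. At least $L/4$ values of $k$ are good for both and have $|K_k|\le44\eta L$. So a single such $k$ works for at least $pL/4$ of these edges.

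Apply Lemma~\ref{lem:rank} to $V_k$, with terminals $K_k$ and with the axis edges below $V_k$ as sinks. The edges of $C_k\setminus K_k$ are frozen as in $F^*$, and the parities are adjusted accordingly. A finite edge set with even degree at every face of $H$ is the boundary of a finite set of sites of $H$. Hence a GSP for which $k$ is good restricts to some $F_\tau$. The lemma gives $pL/4\le44\eta L+1$, which is false for large $L$.
\end{proof}

\subsection{From the boundary to the bulk}

It remains to show that an undetermined edge anywhere would produce one on the axis. This is the analogue, for the set of all ground states, of the tethering step in \cite{ADNS,AD}.

\begin{proof}[Proof of Theorem~\ref{thm:half}]
GSP's exist by compactness. Let $\Lambda=[-n,n+1]\times[0,n]$ be a rectangle of sites, with $n\ge1$, and let $A$ be the set of edges inside it. We show that a.s.\ all GSP's agree on $A$.

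Fix $J_{A^c}$. Take a larger box $\Lambda'\subset H$ and fix the spins outside it. For a configuration $\zeta$ on $\Lambda$, taken up to a global flip, let $a(\zeta)$ be the least possible energy of the edges that touch $\Lambda'$ and are not in $A$. Normalize $a$ to have minimum zero, so that $0\le a\le2w(\partial\Lambda)$. Let $\mathcal E$ be the set of all limit points of these functions as $\Lambda'\uparrow H$, with arbitrary boundary spins. It does not depend on $J_A$. For $a\in\mathcal E$, put
\[
f_a(J_A)=\max_\zeta\Big\{\sum_{e\in A}J_e\zeta_e-a(\zeta)\Big\}.
\]
By compactness, every GSP restricts to a maximizer for some $a\in\mathcal E$. Conversely, if the maximizer for $a\in\mathcal E$ is unique, then it is the restriction of a GSP. For fixed $a$, the maximizer is unique for Lebesgue-a.e.\ $J_A$.

The rectangle $\Lambda$ has a Hamiltonian circuit, and this circuit contains the axis edge $b$ at the lower left corner. List the sites along it as $x_1,\dots,x_m$, with $b=\langle x_m,x_1\rangle$. By Proposition~\ref{prop:axis} and Fubini's theorem, for a.e.\ $J_{A^c}$ the edge $b$ is determined for Lebesgue-a.e.\ $J_A$. Fix such a $J_{A^c}$, and let $a,a'\in\mathcal E$. The derivative of $f_a-f_{a'}$ in $J_b$ vanishes almost everywhere. So this Lipschitz function does not depend on $J_b$.

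Given $\zeta$ and $1\le j<m$, let $\zeta^j$ be $\zeta$ with $x_1,\dots,x_j$ flipped. Set $J_e=M\zeta_e$ on the circuit edges other than $b$ and $\langle x_j,x_{j+1}\rangle$. Set $J_b=\pm M\zeta_b$, and set the other couplings in $A$ to zero. The nonzero couplings form a spanning tree. So for large $M$, the maximizer for both $a$ and $a'$ is $\zeta$ under the plus sign and $\zeta^j$ under the minus sign. It follows that
\[
(a-a')(\zeta)=(a-a')(\zeta^j).
\]
These flips connect all configurations on $\Lambda$, so $a-a'$ is constant. By the normalization, $a=a'$.

Thus $\mathcal E$ has one element, and for a.e.\ $J_A$ all GSP's agree on $A$. Letting $n\to\infty$ completes the proof.
\end{proof}

\end{document}
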